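\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pb}{\overline{\mathbb P}}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\fw}{\overrightarrow{\Delta}}
\newcommand{\bw}{\overleftarrow{\Delta}}

\begin{document}

\title[Differentiability of the LCS shape]{Differentiability of the shape function\\ for longest common subsequences of random words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the shape function of the longest common subsequence of two independent i.i.d.\ words with the same letter distribution is continuously differentiable in the open quadrant. The result holds for every non-degenerate distribution on a countable alphabet, and for a class of alignment scores that includes edit distance. As a consequence, in two words of length $n$, the probability that a given letter is used by every optimal alignment converges to one half of the Chv\'atal--Sankoff constant. The proof starts from the recent argument that rules out corners in planar percolation with independent weights. The independence of disjoint tubes, which is absent here, is replaced by random supporting functionals that depend only on the past of the two words.
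\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Longest common subsequences and their shape function}
Chv\'atal and Sankoff \cite{CS} showed in 1975 that the longest common subsequence (LCS) of two independent random words of length $n$ has mean length $\gamma n+o(n)$. The value of $\gamma$ is unknown even for fair binary letters. See \cite{Lue} for numerical bounds, \cite{KLM} for large alphabets, and \cite{Ale} for the rate of convergence.

For words of lengths $n\xi_1$ and $n\xi_2$, the mean length is $ng(\xi)+o(n)$. The \emph{shape function} $g$ is concave and homogeneous. Its restriction to $\xi_1+\xi_2=2$ is often called the mean LCS curve.

The LCS is a last-passage time on $\Z^2$ in which the cell $(i,j)$ carries a reward when letter $i$ of the first word equals letter $j$ of the second. The $n^2$ rewards in a square are generated by only $2n$ letters. Two cells in a common row or column therefore share a letter, however far apart they are.

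\subsection{Regularity of the shape function}
The form of $g$ governs the geometry of optimal alignments \cite{AMP,HM}, and differentiability of the mean LCS curve appears as a hypothesis in the study of their local structure \cite{AHM}. Concavity gives differentiability at almost every slope, but says nothing about a prescribed one. To our knowledge, a corner on the diagonal had not been excluded even for fair binary letters.

Two neighboring models point in opposite directions. If the rewards are made independent, then the shape function is explicit and has no corners \cite{Sep}. If one word is periodic and the other is random, then the shape function is piecewise linear and does have corners \cite{BC}.

For independent weights the question was answered recently. OpenAI \cite{OAI} gave a proof of differentiability for planar first-passage percolation with gamma weights. Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS} adapted and extended it to planar last-passage percolation with general i.i.d.\ weights under moment assumptions. Differentiability for certain continuum models in Poissonian environments is proved in \cite{BE}. In all these models, distant regions of the environment are independent.

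\subsection{Main result of this paper}
Theorem~\ref{thm:main} says that $g$ is continuously differentiable in the whole open quadrant. The two words have a common letter distribution, which can be any distribution on a countable alphabet other than a point mass. No direction is excluded, so the theorem also covers the endpoints of any linear pieces of $g$. The same result holds for edit distance. Corollary~\ref{cor:inc} deduces the convergence of the increments of the mean.

\subsection{What is borrowed and what is new}
The guiding idea comes from \cite{OAI,JRS}. A corner supplies two supporting functionals, and together they charge a fixed price for each unit of transverse motion. At a characteristic scale, staying in place is also expensive. A long path is cut into stages, each of which pays in one of these two ways, and the total is more than a geodesic can afford. A change of measure is needed to get the argument started.

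Those papers compare paths with deterministic linear functionals and run independent trials in parallel straight tubes. For words, parallel tubes read essentially the same letters. An unusual stretch of one word can speed up, slow down, or bend all of them together. We therefore use random supporting functionals, let their difference define the transverse coordinate, and measure the characteristic scale by comparing nearby paths with each other.

Several other ingredients are familiar. The random functionals are relatives of the Busemann cocycles of \cite{DH,GRS}, and we obtain them as weak limits, as is done in homogenization \cite{LS}. Lemma~\ref{lem:upper} is a version of Alexander's argument \cite{Ale}. The volume-versus-boundary count in Section~\ref{sec:plant} follows the pattern of \cite{BK,LN}.

\subsection{Organization of the paper}
The model and the results are in Section~\ref{sec:setting}, and Section~\ref{sec:strategy} outlines the proof. Section~\ref{sec:cocycles} builds the random functionals. Section~\ref{sec:plant} contains the change of measure, and Section~\ref{sec:scale} defines the characteristic scale. The proof is completed in Section~\ref{sec:stages} and discussed in Section~\ref{sec:remarks}. Appendix~\ref{app:basic} verifies some standard facts.

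\subsection{Notation and conventions}
We write $e_1=(1,0)$, $e_2=(0,1)$, and $|z|=|z_1|+|z_2|$. Inequalities between points, and the maximum $u\vee v$, are coordinatewise. \emph{Column} $i$ is $\{z\in\Z^2:z_1=i\}$ and \emph{row} $j$ is $\{z\in\Z^2:z_2=j\}$. The \emph{slope} of $z$ is $z_2/z_1$.

\section{Setting and main result}\label{sec:setting}

\subsection{Alignments as paths}
Let $\mu$ be a probability measure on a countable set $\mathcal A$. The letters $(X_i)_{i\in\Z}$ and $(Y_j)_{j\in\Z}$ are independent with law $\mu$. Fix a \emph{score} $\omega:\mathcal A^2\to[0,1]$ such that
\begin{enumerate}[label={\rm(A\arabic*)}]
\item\label{A1} $\omega(a,a)=1$ for every $a\in\mathcal A$, and
\item\label{A2} $\E\,\omega(X_0,Y_0)<1$.
\end{enumerate}

A \emph{path} is a sequence in $\Z^2$ with steps $e_1$, $e_2$, and $e_1+e_2$. The diagonal step that ends at $(i,j)$ has weight $\omega(X_i,Y_j)$, and the other steps have weight zero. For $u\le v$, let $L_{u,v}$ be the largest total weight of a path from $u$ to $v$. A path that attains it is a \emph{geodesic}. The variable $L_{u,v}$ depends only on the $X_i$ with $u_1<i\le v_1$ and the $Y_j$ with $u_2<j\le v_2$.

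If $\omega(a,b)=0$ for $a\ne b$, then $L_{0,(m,n)}$ is the LCS length of $X_1\cdots X_m$ and $Y_1\cdots Y_n$. If $\omega(a,b)=\frac12$ for $a\ne b$, then $m+n-2L_{0,(m,n)}$ is their edit distance. In both cases \ref{A2} says that $\mu$ is not a point mass.

The group $\Z^2$ acts by shifting the two words, and \emph{stationary} means covariant under this action. The \emph{past} of a point $z$ is
\[
\cF_z=\sigma(X_i,\,Y_j:\ i\le z_1,\ j\le z_2).
\]
Passage times between points of $z+\Z^2_{\ge0}$ are jointly independent of $\cF_z$.

\subsection{Differentiability of the shape function}
We use the following standard facts. See Appendix~\ref{app:basic}.
\begin{enumerate}[label={\rm(S\arabic*)}]\itemsep=2pt
\item\label{S1} $L_{u,v}+L_{v,w}\le L_{u,w}$ for $u\le v\le w$. Replacing $u$ by $u-e_i$, or $v$ by $v+e_i$, increases $L_{u,v}$ by an amount in $[0,1]$. Changing one letter changes $L_{u,v}$ by at most $1$.
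\item\label{S2} Suppose $F$ depends on $N$ letters and changes by at most $1$ when one letter is changed. Then $\E e^{\lambda(F-\E F)}\le e^{\lambda^2N/8}$ for all $\lambda\in\R$. Hence $\P\{F-\E F\ge s\}\le e^{-2s^2/N}$ for $s\ge0$.
\item\label{S3} There is a concave, $1$-homogeneous function $g$ on $\R^2_{\ge0}$, nondecreasing and $1$-Lipschitz in each coordinate, with $0\le g(z)\le\min\{z_1,z_2\}$. It satisfies $\E L_{0,z}\le g(z)$ and
\[
\lim_{n\to\infty}\ \frac1n\max_{u\le v\text{ in }[-n,n]^2}\bigl|L_{u,v}-g(v-u)\bigr|=0\qquad\text{almost surely.}
\]
\item\label{S4} $g(1,1)<1$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Under \ref{A1} and \ref{A2}, $g$ is continuously differentiable on $(0,\infty)^2$.
\end{theorem}

Write $\bar L(m,n)=\E L_{0,(m,n)}$.

\begin{corollary}\label{cor:inc}
If $(m_k,n_k)/k\to\xi\in(0,\infty)^2$, then
\[
\bar L(m_k,n_k)-\bar L(m_k-1,n_k)\longrightarrow\partial_1g(\xi).
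\]
For the LCS of two words of length $n$, the probability that every optimal alignment uses position $i$ of the first word does not depend on $i\in\{1,\dots,n\}$. It converges to $g(1,1)/2$ as $n\to\infty$.
\end{corollary}

\subsection{Extreme supporting functionals}\label{sub:extreme}
Let $\hat g(s)=g(1,s)$. By homogeneity, it suffices to prove that $\hat g$ is differentiable at every $\theta>0$. Continuity of the gradient then follows from concavity \cite[Theorem~25.5]{Roc}. Exchanging the two words and transposing $\omega$ preserves the assumptions, so we may take $\theta\le1$.

From here to the end of Section~\ref{sub:proof} we fix $\theta\in(0,1]$ and \emph{assume that $\hat g$ has a corner at $\theta$}. Set
\[
b_\pm=\hat g'(\theta\pm),\qquad a_\pm=\hat g(\theta)-\theta b_\pm,\qquad\varsigma=\tfrac12(b_--b_+)\in(0,\tfrac12].
\]
Define the linear functionals
\[
f_\pm(z)=a_\pm z_1+b_\pm z_2,\qquad f=\tfrac12(f_++f_-),\qquad r(z)=z_2-\theta z_1 .
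\]
Then $f_\pm=f\mp\varsigma r$. By concavity $f_\pm\ge g$ on the quadrant, with equality at $(1,\theta)$. The numbers $a_\pm$ and $b_\pm$ lie in $[0,1]$, and $a_+-a_-=2\varsigma\theta$.

At a point of slope $s$, the left derivative of $g$ in the first coordinate is
\[
\alpha(s)=\hat g(s)-s\hat g'(s+).
\]
The function $\alpha$ is nondecreasing and right-continuous, and $\alpha(\theta)=a_+$.

\begin{lemma}\label{lem:room}
$a_++b_+<1$.
\end{lemma}
\begin{proof}
If $\theta=1$, then $a_++b_+=g(1,1)$ and \ref{S4} applies. If $\theta<1$, then $a_+>a_-\ge0$ gives $a_++b_+<a_+/\theta+b_+=\hat g(\theta)/\theta\le1$.
\end{proof}

\section{Strategy of the proof}\label{sec:strategy}

\emph{Defects.} We replace $f_\pm$ by additive random functionals $B^\pm$ that have means $f_\pm$ and dominate every passage time. The \emph{defect} of a path is the amount by which its weight falls short of their average. Their normalized difference $D$ is a random version of the transverse coordinate $r$. A path that changes $D$ by $w$ has defect at least $\varsigma w$.

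Let $\Phi(t)$ stand, informally, for the least defect of a path that starts near a given level of $D$ and crosses $t$ columns. We prove three statements.
\begin{enumerate}[label={\rm(\alph*)}]\itemsep=2pt
\item $\Phi(t)\le t^{3/5}$ with high probability (Lemma~\ref{lem:upper}).
\item $\Phi(t)\to\infty$ (Proposition~\ref{prop:diverge}).
\item For a suitable $K$, once $\Phi(t)$ is large, $\Phi(Kt)\ge K^{3/4}\Phi(t)$ with probability close to one (Proposition~\ref{prop:step}).
\end{enumerate}
Iterating (c) contradicts (a).

\medskip
\emph{Change of measure.} For (b), we copy a piece of the past of $Y$ into the future of $X$. This plants a perfect match next to a given point, out of reach of the paths through that point. Those paths then incur a defect.

\medskip
\emph{Characteristic scale.} Defects depend on the entire past, so we also need a local quantity. The \emph{local gain} $H_t(x)$ is the advantage, over $t$ columns, of starting near $x$ rather than at $x$. It depends only on letters in the future of $x$. The characteristic width $W_t$ is an upper quantile of $H_t$.

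\medskip
\emph{Stages.} Cut a path across $Kt$ columns into stages. In each stage it either changes $D$ by an amount of order $W_t$, or it passes close to a point with local gain at least $W_t$. Either way it pays a defect of order $W_t$. Hence $W_t$ is much smaller than $\Phi(Kt)$. In addition, the best path across $Kt$ columns has a small defect on most blocks of $t$ columns. By the definition of $W_t$, a typical starting point does almost as well as that path. This gives (c).

\section{Random supporting functionals}\label{sec:cocycles}

\subsection{Construction}
\begin{lemma}\label{lem:cocycle}
There are stationary random fields $B^\pm(u,v)$, $u,v\in\Z^2$, with the following properties, almost surely.
\begin{enumerate}[label={\rm(\roman*)}]\itemsep=2pt
\item $B^\pm(u,v)+B^\pm(v,w)=B^\pm(u,w)$ and $0\le B^\pm(u,u+e_i)\le1$.
\item $B^\pm(u,v)\ge L_{u,v}$ for $u\le v$.
\item $B^\pm(u,v)$ is $\cF_{u\vee v}$-measurable and has mean $f_\pm(v-u)$.
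\item $B^\pm(0,z)=f_\pm(z)+o(|z|)$ as $|z|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sign and $\lambda\in(0,1)$. Let $h(z)=f_\pm(z)+\lambda(z_1+z_2)$ and
\[
G(v)=\sup_{u\le v}\bigl[L_{u,v}-h(v-u)\bigr]\ge0 .
\]
Since $\E L_{u,v}\le f_\pm(v-u)$, \ref{S2} shows that the term with index $u\neq v$ exceeds $s\ge0$ with probability at most $e^{-2\lambda^2|v-u|-4\lambda s}$. So $G(v)$ is integrable. It is also stationary and $\cF_v$-measurable.

The field $B_\lambda(u,v)=G(v)-G(u)+h(v-u)$ is additive and has mean $h(v-u)$. By superadditivity, $B_\lambda(u,v)\ge L_{u,v}\ge0$ for $u\le v$. Next,
\[
G(v+e_i)+h(e_i)=\sup_{u\le v+e_i}\bigl[L_{u,v+e_i}-h(v-u)\bigr].
\]
The terms with $u\le v$ are at most $G(v)+1$, by \ref{S1}. For the other terms $L_{u,v+e_i}=0$, and they are at most $h(e_i)\le1+\lambda$. Thus $B_\lambda(v,v+e_i)\le1+\lambda$.

Take a sequence $\lambda\to0$ along which every $B_\lambda(u,v)$ converges weakly in $L^2$. Linear identities, almost sure inequalities, and measurability pass to weak limits. This gives stationarity and (i)--(iii).

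If $z_1z_2\ne0$, then the shift by $z$ is a product of two Bernoulli shifts and is ergodic. Hence $B^\pm(0,nz)/n\to f_\pm(z)$ almost surely. The directions of such $z$ are dense, and $B^\pm(0,\cdot)$ is $1$-Lipschitz, so (iv) follows.
\end{proof}

\subsection{Defects and the transverse coordinate}
Define
\[
B=\frac{B^++B^-}2,\qquad D(z)=\frac{B^-(0,z)-B^+(0,z)}{2\varsigma},\qquad\kappa=\frac1{2\varsigma}\ge1 .
\]
Then $D(z)=r(z)+o(|z|)$, and $D$ changes by at most $\kappa$ between nearest neighbors. For $u\le v$, the \emph{defect} is
\[
\Delta(u,v)=B(u,v)-L_{u,v}.
\]
It is additive over consecutive pieces of a geodesic. Since $B^\pm(u,v)=B(u,v)\mp\varsigma[D(v)-D(u)]$, Lemma~\ref{lem:cocycle}(ii) gives the basic inequality
\begin{equation}\label{eq:price}
\Delta(u,v)\ \ge\ \varsigma\,|D(v)-D(u)| .
\end{equation}

For $t\ge1$, the least forward and backward defects at $x$ are
\[
\fw_t(x)=\min_{v\ge x,\ v_1=x_1+t}\Delta(x,v)\qquad\text{and}\qquad\bw_t(x)=\min_{u\le x,\ u_1=x_1-t}\Delta(u,x).
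\]
The minima are attained, by \eqref{eq:price} and because $|D|\to\infty$ along each column. Both quantities are nondecreasing in $t$, and $\bw_t(x)$ is $\cF_x$-measurable.

For $x$ and $z$ in the same column,
\begin{equation}\label{eq:lip}
|\fw_t(x)-\fw_t(z)|\le2|x-z| .
\end{equation}
To check this, let $z\le x$. For $v\ge x$ we have $\Delta(z,v)\le|x-z|+\Delta(x,v)$. For $v\ge z$, the point $v'=v\vee x$ satisfies $L_{x,v'}\ge L_{z,v}-|x-z|$ and $B(x,v')\le B(z,v)+|x-z|$.

\begin{lemma}\label{lem:upper}
$\E\fw_t(0)\le\sqrt{t\log(et+e)}$.
\end{lemma}

\begin{proof}
Let $\delta=\inf\{f(z)-\E L_{0,z}:z\ge0,\ z_1=t\}$. Since $\E\Delta(0,z)=f(z)-\E L_{0,z}$, we have $\E\fw_t(0)\le\delta$.

Let $w=(nt,\lfloor\theta nt\rfloor)$. Then $L_{0,w}$ is the maximum of $\sum_{k=1}^nL_{z^{k-1},z^k}$ over the chains $0=z^0\le\dots\le z^n=w$ with $z^k$ in column $kt$. There are at most $\binom{nt+n}n\le(et+e)^n$ chains. Each sum has mean at most $f(w)-n\delta$ and satisfies \ref{S2} with $N=2nt$. Therefore, for every $\lambda>0$,
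\[
\E L_{0,w}\le f(w)-n\delta+\frac{n\log(et+e)}\lambda+\frac{\lambda nt}4 .
\]
Optimize in $\lambda$, divide by $n$, and let $n\to\infty$. Both $\E L_{0,w}/n$ and $f(w)/n$ tend to $t\hat g(\theta)$, and the bound on $\delta$ follows.
\end{proof}

\section{Change of measure}\label{sec:plant}

\begin{proposition}\label{prop:diverge}
For every $M<\infty$, $\P\{\bw_t(0)\le M\}\to0$ as $t\to\infty$.
\end{proposition}

The proof uses the following modified law. For $k\ge1$, let $\P_k$ be the law of the two words after $X_1,\dots,X_k$ are overwritten by $Y_{1-k},\dots,Y_0$. It has these properties:
\begin{itemize}\itemsep=2pt
\item $\P_k\ll\P$, because the alphabet is countable.
\item $\P_k=\P$ on $\cF_0$.
\item The pair $\bigl((X_i)_{i\in\Z},(Y_j)_{j\ge1}\bigr)$ has the same law under $\P_k$ as under $\P$.
\item $L_{-ke_2,\,ke_1}=k$ holds $\P_k$-almost surely, by \ref{A1}.
\end{itemize}
The fields $B^\pm$ remain the same functions of the letters. By absolute continuity, Lemma~\ref{lem:cocycle}(i)--(ii) hold $\P_k$-almost surely.

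\begin{lemma}\label{lem:plant}
There are an integer $\Lambda\ge3$ and $c_0>0$ such that, with $\P_k$-probability tending to one as $k\to\infty$, every $q\in\Z^2_{\ge0}$ with $\max\{q_1,q_2\}=\Lambda k$ satisfies
\[
\max\{B^+(0,q),B^-(0,q)\}\ \ge\ L_{0,q}+c_0k .
\]
\end{lemma}

\begin{proof}
Let $c_1=1-a_+-b_+$, which is positive by Lemma~\ref{lem:room}. By the right-continuity of $\alpha$, we can choose $\Lambda$ so that $\alpha(\theta\Lambda/(\Lambda-2))\le a_++c_1/2$.

Below, $o(k)$ denotes errors that are uniform in the points involved and that, divided by $k$, tend to zero in $\P_k$-probability. The second and third properties of $\P_k$, with Lemma~\ref{lem:cocycle}(iv) and \ref{S3}, give
\[
B^-(-ke_1,0)=ka_-+o(k),\qquad B^+(-ke_2,0)=kb_++o(k),
\]
and $L_{u,v}=g(v-u)+o(k)$ for all $u\le v$ in $[-k,\Lambda k]\times[0,\Lambda k]$.

\smallskip
\emph{Case 1: $q_2\ge\theta(q_1+k)$.} By concavity, $g(q+ke_1)-g(q)\ge k\,\alpha(q_2/(q_1+k))\ge ka_+$. Hence
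\[
B^-(0,q)\ge L_{-ke_1,q}-B^-(-ke_1,0)\ge L_{0,q}+k(a_+-a_-)+o(k).
\]

\emph{Case 2: $q_2<\theta(q_1+k)$.} Since $\theta\le1$, we have $q_1\ge(\Lambda-1)k$. So the slope of $q-ke_1$ is at most $\theta\Lambda/(\Lambda-2)$, and concavity gives $g(q)-g(q-ke_1)\le k(a_++c_1/2)$. Using the planted match,
\begin{align*}
B^+(0,q)&\ge L_{-ke_2,ke_1}+L_{ke_1,q}-B^+(-ke_2,0)\\
&\ge L_{0,q}+k\bigl(1-b_+-a_+-\tfrac12c_1\bigr)+o(k)=L_{0,q}+\tfrac12c_1k+o(k).
\end{align*}
Any positive $c_0<\min\{a_+-a_-,\,c_1/2\}$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diverge}]
Call $x$ \emph{cheap} if $\bw_t(x)\le M$ for all $t$. This event is in $\cF_x$. By monotonicity in $t$, we have to show that it has probability zero. Suppose that it does not.

For an integer $\ell\ge1$, call $x$ a \emph{trap} if, for all $u\le v$,
\[
u\le x,\quad\Delta(u,v)\le M,\quad|D(v)-D(x)|\le1\qquad\Longrightarrow\qquad v\le x+(\ell,\ell).
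\]

\emph{1.\ Cheap traps occur for some $\ell$.} Let $\rho$ be the largest value of $|p|$ among the points $p\le0$ on the coordinate axes with $|D(p)|\le1+M/\varsigma$. It is $\cF_0$-measurable. It is finite because $r(e_1)$ and $r(e_2)$ are nonzero. Fix $\rho_0$ such that the event
\[
E=\{0\text{ is cheap and }\rho\le\rho_0\}\in\cF_0
\]
has positive probability. Choose $k$ so large that $c_0k>2M+2\rho_0$ and the event of Lemma~\ref{lem:plant} meets $E$ with positive $\P_k$-probability. The intersection then has positive $\P$-probability as well. We claim that on it $0$ is a trap, with $\ell=\Lambda k$.

If not, take $u$ and $v$ that violate the definition, and a geodesic between them. Let $p$ be its last point with $p\le0$, and let $q'$ be its first point with $\max\{q'_1,q'_2\}=\ell$. The point $p$ lies on an axis, and $|D(p)|\le1+M/\varsigma$ by \eqref{eq:price}. Thus $|p|\le\rho_0$.

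The two numbers $B^\pm(p,q')-L_{p,q'}$ are nonnegative and have average at most $M$. So each is at most $2M$. Put $q=q'\vee0$, so that $|q-q'|\le\rho_0$. For both signs, Lemma~\ref{lem:cocycle}(i) and \ref{S1} give
\[
B^\pm(0,q)\le B^\pm(p,q')+\rho_0\le L_{p,q'}+2M+\rho_0\le L_{0,q}+2M+2\rho_0 .
\]
This contradicts Lemma~\ref{lem:plant} and proves the claim.

\smallskip
\emph{2.\ Counting.} Let $x$ and $x'$ be cheap traps with $|D(x)-D(x')|\le1$. For each $t$, there is a point $u\le x'$ in column $x'_1-t$ with $\Delta(u,x')\le M$. By \eqref{eq:price}, $D(u)$ stays bounded as $t\to\infty$. Since $D(u)=r(u)+o(|u|)$, both coordinates of $u$ tend to $-\infty$, and eventually $u\le x$. As $x$ is a trap, $x'\le x+(\ell,\ell)$. By symmetry, $x\le x'+(\ell,\ell)$.

On $[0,n)^2$ the values of $D$ are covered by at most $4\kappa n+1$ unit intervals. So this square contains at most $(4\kappa n+1)(\ell+1)^2$ cheap traps. By step 1 and stationarity, their expected number is a positive constant times $n^2$. This is impossible for large $n$.
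\end{proof}

\section{Characteristic scale}\label{sec:scale}

\subsection{Level lines of $D$}
For an integer $i\ge0$ and a \emph{label} $c\in\R$, let $x(i,c)$ be the lowest point $(i,j)$ with $j\ge0$ and $D(i,j)\ge c$. By Lemma~\ref{lem:cocycle}(iii),
\begin{equation}\label{eq:stop}
\{x(i,c)=z\}\in\cF_z .
\end{equation}
We say that $x(i,c)$ is \emph{proper} if $0\le D(x(i,c))-c\le\kappa$. This holds whenever $c>D(i,0)$.

For an interval $I=[i,i']$ with integer endpoints $0\le i<i'$, the \emph{cost} of the label $c$ on $I$ is
\[
\Phi(I)=\min\bigl\{\Delta(u,v)+\varsigma|D(u)-c|:\ u\le v,\ u_1=i,\ v_1=i'\bigr\}.
\]
The minimum is attained, by \eqref{eq:price}. We call a geodesic between a minimizing pair an \emph{optimal path} for $I$. Applying \eqref{eq:price} to its initial pieces gives
\begin{equation}\label{eq:mono}
|D-c|\le\Phi(I)/\varsigma\ \text{ on an optimal path,}\qquad\text{and}\qquad\Phi(J)\le\Phi(I)\ \text{ for }J\subset I .
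\end{equation}
Also, if $x(i,c)$ is proper, then
\begin{equation}\label{eq:costfw}
\Phi([i,i+t])\le\fw_t(x(i,c))+\tfrac12 .
\end{equation}

To make level lines pass through typical points, we randomize the label. Under $\P^R$, the label $c$ is uniform on $[0,R]$ and independent of the letters. Write $\Pb=\limsup_{R\to\infty}\P^R$. This set function is finitely subadditive. For fixed $i$ and $s$, the point $x(i,c+s)$ is proper outside an event of $\Pb$-probability zero.

\begin{lemma}\label{lem:transfer}
Let $\mathcal S\subset\Z^2$ be a stationary random set. For $i\ge0$, $s\in\R$, and $w>0$,
\[
\Pb\bigl\{\text{some }z\in\mathcal S\text{ in column }i\text{ has }|D(z)-c-s|\le w\bigr\}\le2w\,\P\{0\in\mathcal S\}.
\]
\end{lemma}

\begin{proof}
Given the letters, the probability under $\P^R$ is at most $2w/R$ times the number of $z\in\mathcal S$ in column $i$ with $s-w\le D(z)\le R+s+w$. We have $D(i,j)/j\to1$ as $|j|\to\infty$. By Birkhoff's theorem for the shift by $e_2$, this number divided by $R$ converges almost surely to a variable with mean $\P\{0\in\mathcal S\}$. The conditional probabilities are bounded by $1$, so the reverse Fatou lemma applies.
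\end{proof}

\begin{lemma}\label{lem:cost}
Fix $M>0$. As $t\to\infty$, uniformly over intervals $I$ of length $t$,
\[
\Pb\{\Phi(I)>t^{3/5}+1\}\to0\qquad\text{and}\qquad\Pb\{\Phi(I)\le M\}\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:costfw} and Lemma~\ref{lem:transfer}, the first quantity is at most $2\kappa\,\P\{\fw_t(0)>t^{3/5}\}$. This tends to zero by Lemma~\ref{lem:upper}. If $\Phi(I)\le M$, then the endpoint $v$ of an optimal path has $\bw_t(v)\le M$ and $|D(v)-c|\le M/\varsigma$. So the second quantity is at most $(2M/\varsigma)\,\P\{\bw_t(0)\le M\}$. This tends to zero by Proposition~\ref{prop:diverge}.
\end{proof}

\subsection{Regular points}
The rest of this section depends on an integer $K\ge2$ and a number $A\ge\kappa$, which are chosen in Section~\ref{sub:constants}. Set
\[
\eta=\min\Bigl\{\frac\varsigma4,\ \frac\theta2,\ \frac1{5K}\Bigr\}\le\frac18 .
\]
A point $x$ is \emph{regular} if, for all $z\in\Z^2$,
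\[
|B(x,z)-f(z-x)|\le\eta|z-x|+A\quad\text{and}\quad|D(z)-D(x)-r(z-x)|\le\eta|z-x|+A .
\]
The regular points form a stationary set. By Lemma~\ref{lem:cocycle}(iv), for fixed $K$ the probability that $0$ is regular tends to one as $A\to\infty$.

\begin{lemma}\label{lem:regular}
Let $x$ be regular, let $z\in\Z^2$, and put $\delta=|D(z)-D(x)|+A$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $z$ is in the column of $x$, then $|z-x|\le2\delta$. If $z$ is in the row of $x$, then $|z-x|\le2\delta/\theta$.
\item If $z_1-x_1\ge4\delta/\theta$, then $z_2-x_2\ge\theta(z_1-x_1)/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z-x=(p,s)$. Regularity gives $|s-\theta p|\le\delta+\eta|p|+\eta|s|$. Taking $p=0$ or $s=0$ proves (i). In (ii), $\delta+\eta p\le3\theta p/4$, and so $s+\eta|s|\ge\theta p/4$. Hence $s>0$ and $2s\ge\theta p/4$.
\end{proof}

\subsection{Local gain}
Fix $x\in\Z^2$ and $t\ge1$. The \emph{entrance points} of $x$ are $x+le_1$ and $x+le_2$, for $0\le l\le t$. For an entrance point $x'$, let
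\[
V(x')=\max\bigl\{L_{x',y}-f(y-x'):\ y\ge x',\ y_1=x_1+t,\ y_2\le x_2+2t\bigr\}.
\]
The \emph{local gain} at $x$ is
\[
H_t(x)=\max_{x'}\Bigl[V(x')-V(x)-\frac{|x'-x|}K\Bigr]\ \ge0,
\]
with the maximum taken over the entrance points. It is bounded, stationary, independent of $\cF_x$, and measurable with respect to $\cF_{x+(t,2t)}$.

Fix $\e=1/100$. The \emph{characteristic width} $W_t$ is a number such that
\begin{equation}\label{eq:W}
\P\{H_t(0)\ge W_t\}\ge\e\qquad\text{and}\qquad\P\{H_t(0)>W_t\}\le\e .
\end{equation}

The next lemma compares the local gain with the defects. A fluctuation shared by all nearby paths cancels in this comparison.

\begin{lemma}\label{lem:gain}
Let $t\ge16A$. Let $x$ and $y^*$ be regular points with $y^*_1=x_1+t$ and $|D(y^*)-D(x)|\le\kappa$.
\begin{enumerate}[label={\rm(\roman*)}]\itemsep=2pt
\item If $\fw_t(x)\le\varsigma t/8$, then $H_t(x)\le\frac32\fw_t(x)+6A$.
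\item Let $x'$ be an entrance point with $l=|x'-x|\le t/8$. Let $y\ge x'$ be in column $x_1+t$, with $\Delta(x',y)\le\varsigma t/8$. Then
\[
\fw_t(x)\le2H_t(x)+3\Delta(x',y)+\frac{4l}K+12A .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'$ be any entrance point and $y\ge x'$ any point of column $x_1+t$. Write $l=|x'-x|$ and $\Delta=\Delta(x',y)$. By \eqref{eq:price} and the regularity of $x$,
\begin{equation}\label{eq:Dy}
|D(y)-D(x)|\le\Delta/\varsigma+2l+A .
\end{equation}
Lemma~\ref{lem:regular}(i) at $y^*$ then gives $|y-y^*|\le2\Delta/\varsigma+4l+6A$.

Let $\beta(z)=B(0,z)-f(z)$ and $v_0=\beta(y^*)-\beta(x)$. We have the identity
\[
L_{x',y}-f(y-x')=\beta(y)-\beta(x')-\Delta .
\]
By the regularity of $x$ and $y^*$,
\[
|\beta(y)-\beta(x')-v_0|\le\eta l+\eta|y-y^*|+2A\le\tfrac12\Delta+l/K+3A .
\]
Consequently
\begin{equation}\label{eq:two}
v_0-\tfrac32\Delta-l/K-3A\ \le\ L_{x',y}-f(y-x')\ \le\ v_0-\tfrac12\Delta+l/K+3A .
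\end{equation}

Suppose that $\Delta\le\varsigma t/8$ and $l\le t/8$, and put $s=y_2-x_2\ge0$. By \eqref{eq:Dy} and the regularity of $x$,
\[
s-t\le r(y-x)\le\Delta/\varsigma+2l+2A+\eta(t+s)\le t/2+(t+s)/8 .
\]
So $s\le2t$, and $y$ is one of the points allowed in the definition of $V(x')$.

For (i), \eqref{eq:two} now gives $V(x)\ge v_0-\frac32\fw_t(x)-3A$. It also gives $V(x')\le v_0+l/K+3A$ for every entrance point. For (ii), \eqref{eq:two} gives $V(x)\le v_0-\frac12\fw_t(x)+3A$ and $V(x')\ge v_0-\frac32\Delta-l/K-3A$. In each case, substitute the two bounds into the definition of $H_t(x)$.
\end{proof}

\section{Stages and the exclusion of corners}\label{sec:stages}

\subsection{Choice of constants}\label{sub:constants}
Let $m=\lceil16/\theta\rceil$ and $C_1=500/(\theta\varsigma)$. Choose an integer $n\ge2C_1$ so large that, with $K=n^8$,
\begin{equation}\label{eq:n}
(2K+1)\,n^7\,(1-\e)^{\lfloor n/m\rfloor}\le\e .
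\end{equation}
Then choose $A\ge\kappa$ so large that
\begin{equation}\label{eq:A}
2\kappa(2K+1)(K+1)\,\P\{0\text{ is not regular}\}\le\e .
\end{equation}
These constants are now fixed. Below, ``large $t$'' refers to a threshold that may depend on them.

\subsection{Growth from one scale to the next}
\begin{proposition}\label{prop:step}
The following holds for all large $t$. Let $I=[i_0,i_0+Kt]$ with $i_0\ge0$. Let $J$ be one of the $K$ blocks $[i_0+jt,\,i_0+(j+1)t]$ of $I$, chosen uniformly and independently of the letters and the label. Then, outside an event of $\Pb$-probability at most $6\e$,
\[
\Phi(J)\ge1\qquad\text{and}\qquad\Phi(I)\ge K^{3/4}\,\Phi(J).
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi(I)$ and let $\pi$ be an optimal path for $I$, selected by a fixed rule. Let $\pi(i)$ be its first point in column $i$. Set
\[
W=\min\{W_t,\,\varsigma t/8\}\qquad\text{and}\qquad c_k=c+kW/64\quad\text{for }|k|\le K .
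\]
Divide $I$ into $n^7$ \emph{stages}, each made of $n$ consecutive blocks.

\smallskip
\emph{1.\ Good events.} Let $E_1$ be the event that $x(i_0+jt,c_k)$ is proper and regular for all $0\le j\le K$ and $|k|\le K$. By Lemma~\ref{lem:transfer} and \eqref{eq:A}, $\Pb(E_1^c)\le\e$.

Let $p=\lfloor n/m\rfloor$. For a stage with left endpoint $i'$ and an index $k$, the \emph{trial points} are
\[
x^j=x(i'+jmt,\,c_k),\qquad0\le j<p .
\]
Call them \emph{separated} if $x^j_2\ge x^{j-1}_2+2t$ for all $1\le j<p$. On $E_1$ they are separated for large $t$, by Lemma~\ref{lem:regular}(ii) and the choice of $m$.

Condition on $c$. Consider the event that $x^j=z$, that $x^0,\dots,x^j$ are separated, and that $H_t<W$ at $x^0,\dots,x^{j-1}$. By \eqref{eq:stop} and the measurability of $H_t$, this event belongs to $\cF_z$. It is therefore independent of $H_t(z)$. By \eqref{eq:W} and induction on $j$,
\[
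\P^R\{\text{the trial points are separated and all have }H_t<W\}\le(1-\e)^p .
\]
Let $E_2$ be the event that this happens for no stage and no $k$. By \eqref{eq:n}, $\Pb(E_2^c)\le\e$.

Write $J=[i,i+t]$, and define four more events:
\begin{align*}
E_3&=\{\Phi\le(Kt)^{3/5}+1\},&E_4&=\{\Phi(J)>2C_1A\},\\
E_5&=\{H_t(x(i,c))\le W_t\},&E_6&=\{\Delta(\pi(i),\pi(i+t))\le\Phi/(\e K)\}.
\end{align*}
Each fails with $\Pb$-probability at most $\e$ when $t$ is large. For $E_3$ and $E_4$ this is Lemma~\ref{lem:cost}. For $E_5$ it follows from \eqref{eq:stop} and \eqref{eq:W}. For $E_6$ it follows from Markov's inequality, since the defects of $\pi$ over the $K$ blocks add up to at most $\Phi$.

From now on we work on $E_1\cap\dots\cap E_6$.

\smallskip
\emph{2.\ Every stage pays.} We claim that
\begin{equation}\label{eq:Wbound}
W_t\le64A+\frac{64\,\Phi}{\varsigma n^7}.
\end{equation}
By $E_3$, the right side is less than $\varsigma t/8$ for large $t$. So it suffices to prove the bound with $W$ in place of $W_t$. Suppose that it fails. Then $W>64A$ and $\Phi<\varsigma n^7W/64$.

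Consider a stage with left endpoint $i'$. By \eqref{eq:mono}, $|D(\pi(i'))-c|\le KW/64$. So there is $|k|\le K$ with $|D(\pi(i'))-c_k|\le W/64$. By $E_1$ and $E_2$, some trial point $x$ of this stage and this $k$ has $H_t(x)\ge W$. Apply Lemma~\ref{lem:gain}(i) with $y^*=x(x_1+t,c_k)$. It gives
\[
\fw_t(x)\ge\min\bigl\{\varsigma t/8,\ \tfrac23(W-6A)\bigr\}\ge W/2 .
\]
Let $z=\pi(x_1)$. There are two possibilities.
\begin{itemize}\itemsep=2pt
\item \emph{The path has moved}: $|D(z)-D(\pi(i'))|>W/64$. Then $\Delta(\pi(i'),z)\ge\varsigma W/64$, by \eqref{eq:price}.
\item \emph{The path has stayed}: $|D(z)-D(\pi(i'))|\le W/64$. Then $|D(z)-D(x)|\le W/32+A$. Lemma~\ref{lem:regular}(i) gives $|z-x|\le W/16+4A\le W/8$. By \eqref{eq:lip},
\[
\Delta(z,\pi(x_1+t))\ge\fw_t(z)\ge W/4 .
\]
\end{itemize}
In both cases $\pi$ has defect at least $\varsigma W/64$ within the stage. Adding over the $n^7$ stages gives $\Phi\ge\varsigma n^7W/64$. This contradiction proves \eqref{eq:Wbound}.

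\smallskip
\emph{3.\ The cost of the block $J$.} Let $x=x(i,c)$ and $y=\pi(i+t)$. By \eqref{eq:mono}, every point of $\pi$ satisfies $|D-D(x)|\le\Phi/\varsigma+A$. By $E_3$, this bound is $o(t)$. Lemma~\ref{lem:regular}(ii) therefore gives $y_2>x_2$ for large $t$.

If $\pi(i)\ge x$, put $x'=\pi(i)$. Otherwise let $x'$ be the first point of $\pi$ in the row of $x$. In both cases $x'\ge x$, and $x'$ lies on $\pi$ between $\pi(i)$ and $y$. By Lemma~\ref{lem:regular}(i) and $E_6$,
\[
l=|x'-x|\le\frac2\theta\Bigl(\frac\Phi\varsigma+2A\Bigr)\qquad\text{and}\qquad\Delta(x',y)\le\frac\Phi{\e K}.
\]
Both bounds are $o(t)$. So Lemma~\ref{lem:gain}(ii) applies for large $t$, with $y^*=x(i+t,c)$. Combining it with \eqref{eq:costfw}, $E_5$, and \eqref{eq:Wbound},
\[
\Phi(J)\le2W_t+\frac{3\Phi}{\e K}+\frac{4l}K+12A+\frac12\le C_1\Bigl(\frac\Phi{n^7}+A\Bigr).
\]
By $E_4$, $C_1A<\Phi(J)/2$, and in particular $\Phi(J)\ge1$. Hence
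\[
\Phi\ge\frac{n^7}{2C_1}\,\Phi(J)\ge n^6\,\Phi(J)=K^{3/4}\,\Phi(J).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}
Choose $k_0$ so that Proposition~\ref{prop:step} holds for $t\ge K^{k_0}$, and let $N>k_0$. Put $I_N=[0,K^N]$. Given $I_{k+1}$, let $I_k$ be a uniformly chosen one of its $K$ blocks of length $K^k$. Call $k\in\{k_0,\dots,N-1\}$ \emph{successful} if $\Phi(I_k)\ge1$ and $\Phi(I_{k+1})\ge K^{3/4}\Phi(I_k)$.

For fixed $N$, only finitely many intervals are involved. So for large $R$, each $k$ is unsuccessful with $\P^R$-probability at most $0.07$. By Markov's inequality, with probability at least $1/2$ at least $0.86(N-k_0)$ indices are successful. By \eqref{eq:mono}, $\Phi(I_k)$ is nondecreasing in $k$. On this event, therefore,
\[
\Phi(I_N)\ge K^{0.75\cdot0.86\,(N-k_0)}=K^{0.645\,(N-k_0)} .
\]
For large $N$, the right side exceeds $K^{3N/5}+1$. Thus
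\[
\Pb\{\Phi(I_N)>K^{3N/5}+1\}\ge\tfrac12\qquad\text{for all large }N,
\]
which contradicts Lemma~\ref{lem:cost}. So $\hat g$ has no corner at $\theta$. By the reduction in Section~\ref{sub:extreme}, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:inc}}
For $m\ge1$, a path from $(0,0)$ to $(m+1,n)$ and a path from $(1,0)$ to $(m,n)$ share a vertex, by planarity. Exchanging their tails gives
\[
L_{(0,0),(m,n)}+L_{(1,0),(m+1,n)}\ge L_{(0,0),(m+1,n)}+L_{(1,0),(m,n)} .
\]
Taking expectations shows that $\bar L(\cdot,n)$ is concave.

So for small $\delta>0$, the increment in the corollary lies between the difference quotients of $\bar L(\cdot,n_k)$ over $[m_k-\lfloor\delta k\rfloor,m_k]$ and over $[m_k,m_k+\lfloor\delta k\rfloor]$. These converge to the corresponding difference quotients of $g$. Let $\delta\to0$ and use Theorem~\ref{thm:main}.

For the LCS, deleting $X_i$ lowers the length by one if every optimal alignment uses position $i$. Otherwise it leaves the length unchanged. The shortened word is again i.i.d., so the probability in question equals $\bar L(n,n)-\bar L(n-1,n)$. This converges to $\partial_1g(1,1)$, which is $g(1,1)/2$ by symmetry and homogeneity.\qed

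\section{Remarks on the proof}\label{sec:remarks}

\subsection{Where the assumptions enter}
Assumption \ref{A1}, the countability of the alphabet, and the equality of the two letter distributions are needed only in Section~\ref{sec:plant}. The equality ensures that the copied piece of $Y$ is a typical piece of $X$. Assumption \ref{A2} enters through Lemma~\ref{lem:room}. It cannot be dropped, because for $\omega\equiv1$ the shape function is $\min\{z_1,z_2\}$.

\subsection{Independence}
The proof never asks two parallel paths to be independent. Its repeated trials take place one after another along a level line of $D$. The position of that line is determined by the past, by \eqref{eq:stop}, so each trial reads new letters of both words. If one word is periodic, then its future is determined by its past, and neither the trials nor the change of measure are available. This is consistent with the corners found in \cite{BC}.

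\subsection{What is not proved}
The argument gives no modulus of continuity for $\nabla g$, and it says nothing about strict concavity. It does not cover words with different letter distributions, general scoring matrices, or common subsequences of three or more words.

\appendix
\section{Basic properties of the model}\label{app:basic}

Concatenating paths gives superadditivity. A path uses each letter in at most one diagonal step, and that step has weight in $[0,1]$. This gives the rest of \ref{S1}. Property \ref{S2} is the bounded differences inequality \cite[Theorem~6.2 and its proof]{BLM}.

For \ref{S3}, the function $z\mapsto\E L_{0,z}$ is superadditive, nondecreasing, and $1$-Lipschitz in each coordinate. Fekete's lemma defines $g$ on rational rays and gives $\E L_{0,z}\le g(z)$. The Lipschitz bound extends $g$ to the quadrant and gives $\E L_{0,z}=g(z)+o(|z|)$ uniformly. A homogeneous superadditive function is concave. The almost sure statement follows from \ref{S2}, a union bound over the $O(n^4)$ pairs $(u,v)$, and the Borel--Cantelli lemma.

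For \ref{S4}, let $\bar\omega=\E\,\omega(X_0,Y_0)<1$ and $0<\delta<\min\{\frac12,1-\bar\omega\}$. If $L_{0,(n,n)}\ge(1-\delta)n$, then some alignment with at least $(1-\delta)n$ aligned pairs has weight at least $(1-\delta)n$. An alignment is determined by the unused positions in the two words. So there are at most $e^{2nh(\delta)}$ such alignments, where $h(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)$. The weight of a fixed alignment is a sum of at most $n$ i.i.d.\ variables in $[0,1]$ with mean $\bar\omega$. By Hoeffding's inequality,
\[
\P\{L_{0,(n,n)}\ge(1-\delta)n\}\le\exp\bigl\{2nh(\delta)-2n(1-\delta-\bar\omega)^2\bigr\}.
\]
For small $\delta$ this tends to zero, and hence $g(1,1)\le1-\delta$.

\end{document}
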